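\documentclass{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\vH}{\mathcal{H}}
\newcommand{\vR}{\mathcal{R}}
\newcommand{\vL}{\mathcal{L}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\title{Rationality of extremal rotation numbers and the Slippery Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

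\begin{document}

\begin{abstract}
Prescribe a rotation number for each generator of a free group, and consider the largest rotation number that a given word then attains in an action on the circle. We prove that this number is rational, whatever real numbers are prescribed, unless the word is conjugate to a power of a generator. This settles the rationality conjecture of Calegari and Walker in a stronger form. We also determine the slippery points of every positive word, and so prove their Slippery Conjecture. The proofs combine finite cyclic covers of circle actions with a closing lemma for words in homeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

Let $\vH$ be the group of increasing homeomorphisms of $\RR$ that commute with $x\mapsto x+1$. Each $g\in\vH$ has a {\it translation number} $\tau(g)=\lim g^N(0)/N$, which reduces modulo $\ZZ$ to the rotation number of the induced map of $S^1$. Let $F$ be the free group on $a_1,\dots,a_d$. For $w\in F$ and $\br=(r_1,\dots,r_d)\in\RR^d$, set
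\[
R(w;\br)=\sup\{\tau(\rho(w))\mid \rho:F\to\vH \text{ is a homomorphism with } \tau(\rho(a_i))=r_i \text{ for all } i\}.
\]
Actions by translations show that $R(w;\br)$ is at least the {\it linear value} $h(w;\br)=\sum_i h_i(w)r_i$, where $h_i(w)$ is the exponent sum of $a_i$ in $w$.

When $d=2$ we write $a,b$ for the generators. The function $R(ab;\cdot)$ was determined by Jankins--Neumann \cite{JN} and Naimi \cite{Naimi}, which completed the classification of the Seifert fibred spaces that carry horizontal foliations. Calegari and Walker \cite{CW} began the study of arbitrary words. They called the stepped graph of $R(w;\cdot)$ a {\it ziggurat}, and explained its shape for {\it positive} words, meaning nonempty words without inverse letters.

\begin{thm}\cite{CW}\label{thm:CW}
If $w$ is a positive word in $a,b$ and $\br\in\QQ^2$, then $R(w;\br)\in\QQ$.
\end{thm}

Their proof is an algorithm based on the monotonicity of positive words, and it later became the main tool in Mann's rigidity theorem for surface groups \cite{Mann}. Calegari and Walker extended Theorem \ref{thm:CW} to words in which one of the generators is never inverted, and posed the general case as a conjecture.

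\begin{conj}[Rationality]\label{conj:rat}
If $w$ is any word in $a,b$ and $\br\in\QQ^2$, then $R(w;\br)\in\QQ$.
\end{conj}

A second conjecture from \cite{CW} concerns the places where the steps of a ziggurat accumulate. For positive $w$, let $R(w;\br-)$ be the supremum of $R(w;\br')$ over all $\br'$ with $r_i'<r_i$ for every $i$. The point $\br$ is {\it slippery} for $w$ if this supremum is not attained.

\begin{conj}[Slippery Conjecture]\label{conj:slip}
If $w$ is a positive word in $a,b$ and $\br$ is slippery for $w$, then $R(w;\br-)=h(w;\br)$.
\end{conj}

Later work has described the fringes of ziggurats \cite{Chowdhury}, and has used contact structures to study ziggurats of foliations on $3$-manifolds with boundary \cite{MZ}. As far as we know, both conjectures have remained open.

\subsection{Main results}
We prove both, in every rank. The first turns out not to need any hypothesis on $\br$.

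\begin{thm}[cf.\ Corollary \ref{cor:rational}]\label{thm:intro-rat}
If $w\in F$ is not conjugate to a power of a generator, then $R(w;\br)$ is rational for every $\br\in\RR^d$.
\end{thm}

For the excluded words $R(w;\br)=h(w;\br)$, so Conjecture \ref{conj:rat} follows. For the second conjecture we find the slippery points themselves. Let $\Gamma(\br)$ be the free product of cyclic groups $\langle a_1\rangle*\dots*\langle a_d\rangle$ in which $a_i$ has the same order as $r_i$ has in $\RR/\ZZ$.

\begin{thm}[cf.\ Theorem \ref{thm:slippery}]\label{thm:intro-slip}
A point $\br$ is slippery for a positive word $w$ if and only if the image of $w$ in $\Gamma(\br)$ is conjugate into a free factor $\langle a_i\rangle$. In that case $R(w;\br-)=h(w;\br)$.
\end{thm}

\subsection{Finite covers and closing}
The task is to show that an action in which $\tau(w)$ is irrational can always be improved. There are two cases, according to whether $\tau(w)$ equals the linear value.

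When it does, we use the idea behind the following theorem of Clay and Ghaswala.

\begin{thm}\cite{CG}\label{thm:CG}
For a group $G$ and $N\geq2$, the product $G\times\ZZ/N\ZZ$ has a circular ordering exactly when $G$ has a circular ordering whose class in $H^2(G;\ZZ)$ is divisible by $N$.
\end{thm}

Their construction passes to the ordered central extension and replaces its cofinal central element $z$ by $z^N$. For actions this is the classical $N$-fold cover, and it divides translation numbers by $N$. In our setting the Euler class $e$ has finite order, so $-e=Ne$ for suitable positive $N$. The mirror image of an action therefore has an $N$-fold cover with the {\it original} Euler class. This converts an action in which $\tau(w)$ is below the linear value into one in which it is above.

When $\tau(w)$ differs from the linear value, we close up an orbit of $w$ by conjugating one generator (Theorem \ref{thm:closing}). The difficulty is that a perturbation which pushes an orbit forward at one letter of $w$ pushes it backward at another. Calegari and Walker isolated this difficulty in their {\it interval game} \cite{CW}, where the push is made on a single interval that the other letters must avoid. We instead spread the push over many returns, in the spirit of Pugh's closing lemma \cite{Pugh}, and let the other letters meet it. The gap between $\tau(w)$ and the linear value is what prevents the pushes from cancelling.

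\subsection{Outline of the paper}
Section \ref{sec:prelim} sets up the spaces of actions and records a compactness lemma and a lexicographic construction. Section \ref{sec:covers} treats the linear value by means of finite covers. The closing lemma occupies Section \ref{sec:closing}, and Section \ref{sec:main} deduces the main results.

\section{Preliminaries}\label{sec:prelim}

\subsection{Translation numbers}
Write $T_s$ for the translation $x\mapsto x+s$, and give $\vH$ the uniform topology. We use the following standard facts; see \cite[Chapter 11]{KH}.

The function $\tau$ is continuous, invariant under conjugation and semiconjugacy, and monotone for the pointwise order on $\vH$. It satisfies $|g^N(x)-x-N\tau(g)|<1$. Let $p,q$ be integers with $q>0$. Then $\tau(g)=p/q$ if and only if $g^q(x)=x+p$ for some $x$. If $g^q(x)\geq x+p$ for some $x$ then $\tau(g)\geq p/q$, and if $g^q(x)<x+p$ for all $x$ then $\tau(g)<p/q$.

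Suppose $\tau(g)=\theta$ is irrational. Then $\tau(T_{-\varepsilon}g)<\theta$ for all $\varepsilon>0$. There is a continuous nondecreasing $\pi:\RR\to\RR$ with $\pi(x+1)=\pi(x)+1$ and $\pi g=\pi+\theta$. Its Stieltjes measure is the unique invariant probability measure $\mu$ of $g$ on $S^1$, and $\theta=\int_{S^1}(g(x)-x)\,d\mu$.

\subsection{Central extensions of free products}
To treat the two conjectures together, we allow some generators to be required to have finite order on the circle. Fix $\br\in\RR^d$ and a set $I$ of indices $i$ for which $r_i$ is rational, say $r_i=p_i/q_i$ in lowest terms with $q_i>0$. Define
\[
\wt\Gamma_I=\langle a_1,\dots,a_d,z\mid z \text{ is central},\ a_i^{q_i}=z^{p_i} \text{ for } i\in I\rangle
\quad\text{and}\quad \Gamma_I=\wt\Gamma_I/\langle z\rangle .
\]
The group $\Gamma_I$ is the free product of the cyclic groups $\langle a_i\rangle$. The group $\wt\Gamma_I$ is an amalgam of torsion-free abelian groups over $\langle z\rangle$, so it is torsion-free.

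Let $\vR_I(\br)$ be the set of homomorphisms $\rho:\wt\Gamma_I\to\vH$ with $\rho(z)=T_1$ and $\tau(\rho(a_i))=r_i$ for all $i$. For $w\in F$ put
\[
R_I(w;\br)=\sup\{\tau(\rho(w))\mid\rho\in\vR_I(\br)\},
\]
so that $R_\emptyset=R$. Conjugating a single $\rho(a_i)$ in $\vH$ preserves membership in $\vR_I(\br)$.

Call $w$ {\it elementary} if its image in $\Gamma_I$ is conjugate into one of the factors $\langle a_i\rangle$. An elementary word is conjugate in $\wt\Gamma_I$ to some $z^ka_i^m$, so $\tau(\rho(w))=h(w;\br)$ for all $\rho\in\vR_I(\br)$. A non-elementary word has infinite order in $\Gamma_I$.

The next lemma uses the conjugation trick of Deroin, Kleptsyn and Navas \cite{DKN}.

\begin{lem}\label{lem:compact}
Every sequence of homomorphisms $\rho_k:F\to\vH$ with all $\tau(\rho_k(a_i))$ bounded has a subsequence that converges after conjugation. In particular, the supremum defining $R_I(w;\br)$ is attained.
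\end{lem}
\begin{proof}
Given $\rho$, let $\nu$ be the probability measure on $S^1$ proportional to $\sum_{g\in F}(2d)^{-|g|}\rho(g)_*\mathrm{Leb}$. It has full support and no atoms, and $\rho(a_i^{\pm1})_*\nu\leq2d\,\nu$. Conjugating $\nu$ to Lebesgue measure makes each $\rho(a_i^{\pm1})$ Lipschitz with constant $2d$. Now apply the Arzel\`a--Ascoli theorem and the continuity of $\tau$.
\end{proof}

\subsection*{Lexicographic actions}
A rational translation number can be made stable by blowing up an orbit.

\begin{lem}\label{lem:blowup}
Let $w$ be non-elementary, and suppose $\tau(\rho(w))=p/q$ for some $\rho\in\vR_I(\br)$. Then there are $\rho'\in\vR_I(\br)$ and $x'\in\RR$ with $\rho'(w)^q(x')>x'+p$.
\end{lem}
\begin{proof}
The element $v=w^qz^{-p}$ of $\wt\Gamma_I$ is nontrivial and fixes a point $x\in\RR$. The stabilizer $G_x$ of $x$ is torsion-free and meets $\langle z\rangle$ trivially. It therefore embeds as a torsion-free subgroup of $\Gamma_I$, and is free by the Kurosh theorem. Being countable and left-orderable, $G_x$ has an orientation-preserving action on $[0,1]$ in which $v$ moves some point to the right.

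Replace each point of the orbit of $x$ by an interval, and let $\wt\Gamma_I$ act on these intervals by the action induced from $G_x$. This gives an action on a line in which $z$ has no fixed point, so we may assume that $z$ acts as $T_1$. Collapsing the intervals is a semiconjugacy to $\rho$, so translation numbers are unchanged.
\end{proof}

\section{Finite covers and the linear value}\label{sec:covers}

The aim of this section is to show that an irrational linear value is never extremal. Call $\rho\in\vR_I(\br)$ {\it regular} if $\rho(a_i)$ is conjugate to $T_{r_i}$ whenever $r_i$ is irrational.

\begin{lem}\label{lem:pingpong}
If $w$ is non-elementary, then $\tau(\rho(w))\in\ZZ$ for some regular $\rho\in\vR_I(\br)$.
\end{lem}
\begin{proof}
In $\Gamma_I$ the word $w$ is conjugate to $a_{i_n}^{m_n}\cdots a_{i_1}^{m_1}$, where $n\geq2$, every syllable is nontrivial, and cyclically consecutive indices are distinct. Let $g_i=T_{r_i}$ if $i\in I$ or $r_i\notin\QQ$. Otherwise choose $g_i$ with $\tau(g_i)=r_i$ so that $0\in S^1$ is not periodic. Each $g_{i_j}^{m_j}$ moves $0\in S^1$, so there is an open arc $U$ around $0$ that each of them moves off itself.

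Choose disjoint closed arcs $V_1,\dots,V_d$, and $k_i\in\vH$ sending $S^1\setminus U$ onto $V_i$. Put $\rho(a_i)=k_ig_ik_i^{-1}$. The $j$th syllable maps $S^1\setminus V_{i_j}$ into $V_{i_j}$. Hence the product of the syllables maps $V_{i_n}$ into itself, and has a fixed point on $S^1$.
\end{proof}

\begin{prop}\label{prop:cover}
If $\tau(\rho(w))<h(w;\br)$ for some regular $\rho\in\vR_I(\br)$, then $R_I(w;\br)>h(w;\br)$.
\end{prop}
\begin{proof}
Let $\bar\rho(a_i)(x)=-\rho(a_i)(-x)$ be the mirror image of $\rho$. The generators now have translation numbers $-\br$, and $\tau(\bar\rho(w))>h(w;-\br)$.

By Dirichlet's theorem there is an integer $N\geq2$ with $(N+1)r_i=n_i+\varepsilon_i$, where $n_i\in\ZZ$, the error $\varepsilon_i$ vanishes when $r_i$ is rational, and the other $\varepsilon_i$ are as small as we please. If $r_i$ is rational, put $g_i=T_{n_i}\bar\rho(a_i)$. If $r_i$ is irrational, write $\bar\rho(a_i)=k_iT_{-r_i}k_i^{-1}$ and put $g_i=k_iT_{Nr_i}k_i^{-1}$. In both cases $\tau(g_i)=Nr_i$, and $g_i$ is close to $T_{n_i}\bar\rho(a_i)$. Integer translations are central in $\vH$, so by continuity
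\[
\tau(w(g_1,\dots,g_d))>h(w;N\br)
\]
once the $\varepsilon_i$ are small enough. For $i\in I$ we also have $g_i^{q_i}=T_{Np_i}$.

Now pass to the $N$-fold cover, by setting $\rho'(a_i)(x)=g_i(Nx)/N$. This divides all translation numbers by $N$. Thus $\rho'\in\vR_I(\br)$ and $\tau(\rho'(w))>h(w;\br)$.
\end{proof}

\begin{rmk}
The action $\rho'$ commutes with $T_{1/N}$, so it gives an action of $\Gamma_I\times\ZZ/N\ZZ$ on $S^1$. The group $H^2(\Gamma_I;\ZZ)=\bigoplus_{i\in I}\ZZ/q_i\ZZ$ is annihilated by $N+1$, so the Euler class $-e$ of $\bar\rho$ equals $Ne$. This is the divisibility condition of Theorem \ref{thm:CG}.
\end{rmk}

\begin{cor}\label{cor:linear}
If $w$ is non-elementary and $h(w;\br)$ is irrational, then $R_I(w;\br)>h(w;\br)$.
\end{cor}
\begin{proof}
Lemma \ref{lem:pingpong} gives a regular action with $\tau(\rho(w))\neq h(w;\br)$. If $\tau(\rho(w))$ is the smaller of the two, apply Proposition \ref{prop:cover}.
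\end{proof}

We end the section by recording what a departure from the linear value says about invariant measures. Write $w=s_m\cdots s_1$ with $s_j=a_{i_j}^{\pm1}$.

\begin{lem}\label{lem:imbalance}
Let $\rho\in\vR_I(\br)$, and suppose that $\theta=\tau(\rho(w))$ is irrational and differs from $h(w;\br)$. Let $\nu_1$ be the invariant probability measure of $\rho(w)$, and put $\nu_{j+1}=\rho(s_j)_*\nu_j$. Then for some $i$,
\[
\sum_{j\,:\,i_j=i}(\nu_j-\nu_{j+1})\neq0 .
\]
\end{lem}
\begin{proof}
The function $u_i(x)=\sup_{N\in\ZZ}\big(\rho(a_i)^N(x)-Nr_i\big)-x$ is bounded, Borel and $1$-periodic. If $s_j=a_i^{\pm1}$, then
\[
\rho(s_j)(x)-x=\pm r_i+u_i(x)-u_i(\rho(s_j)(x)).
\]
Integrating against $\nu_j$ and summing over $j$ gives $\theta=h(w;\br)+\sum_j\int u_{i_j}\,d(\nu_j-\nu_{j+1})$.
\end{proof}

\section{A closing lemma}\label{sec:closing}

Fix $g_1,\dots,g_n\in\vH$ and signs $e_1,\dots,e_n\in\{\pm1\}$. For $C\in\vH$ let
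\[
W_C=g_nC^{e_n}\cdots g_2C^{e_2}g_1C^{e_1}.
\]
This section is devoted to the following theorem.

\begin{thm}\label{thm:closing}
Suppose that $\theta=\tau(W_{\id})$ is irrational. Let $\mu_1$ be the invariant probability measure of $W_{\id}$, and put $\mu_{j+1}=(g_j)_*\mu_j$. If $\sum_{j=1}^ne_j\mu_j\neq0$, then $\tau(W_C)>\theta$ for some $C\in\vH$.
\end{thm}

We first reduce to a model in which the measures have constant densities. We then construct the perturbation in two different ways, depending on the continued fraction of $\theta$.

\subsection{The affine model}
Let $\pi_1$ be a semiconjugacy from $W_{\id}$ to $T_\theta$, and put $\pi_{j+1}=\pi_jg_j^{-1}$. Then $\pi_j$ has Stieltjes measure $\mu_j$, and $\pi_{n+1}=\pi_1-\theta$. After conjugating everything by the homeomorphism $(\id+\pi_1+\dots+\pi_n)/(n+1)$, we may assume that each $\pi_j$ is Lipschitz. The Lipschitz function $\sum e_j\pi_j$ is not constant. So there is a point at which every $\pi_j$ is differentiable and $\sum e_j\pi_j'\neq0$, and we may take this point to be $0$. Put
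\[
\beta_j=\pi_j(0),\qquad \lambda_j=\pi_j'(0)\geq0,\qquad\text{so that}\qquad \sum_je_j\lambda_j\neq0 .
\]
Let $\vL$ be the set of positive values taken by the $\lambda_j$, and write $\lambda_{\min}$ and $\lambda_{\max}$ for its extreme elements.

Let $c$ be a compactly supported homeomorphism of $\RR$. For $b\in\RR$, the {\it kick} of {\it phase} $j$ and {\it centre} $b$ is the homeomorphism
\[
k_{j,b}(b+\lambda_jy)=b+\lambda_jc^{e_j}(y).
\]
If $\lambda_j=0$, the kick is defined to be the identity.

Given a scale $\delta>0$, we assign to each triple $(N,j,l)\in\ZZ\times\{1,\dots,n\}\times\ZZ$ the {\it time} $N$ and the kick of phase $j$ with centre
\[
b=(\beta_j+l-N\theta)/\delta .
\]
For small $\delta$, kicks with the same $(N,j)$ have disjoint supports. The {\it model orbit} over an interval of times is obtained by starting at $0\in\RR$ and applying all kicks with time in that interval, in the lexicographic order of $(N,j)$.

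\begin{lem}\label{lem:transfer}
Suppose there are a homeomorphism $c$, a constant $B$, and a sequence of scales $\delta\to0$, each equipped with integers $N_0$, $P$ and $Q>0$, such that:
\begin{enumerate}
\item $0<P-Q\theta\leq\delta$;
\item for every $B'$, the number of triples with $N_0\leq N<N_0+Q$ and $|b|\leq B'$ is bounded along the sequence;
\item the model orbit over $[N_0,N_0+Q)$ stays in $[-B,B]$ and ends at a point $\geq2$.
\end{enumerate}
Then $\tau(W_C)>\theta$ for some $C\in\vH$.
\end{lem}
\begin{proof}
Let $\supp c\subset[-M,M]$. For small $\delta$, define $C$ by $C(l+\delta y)=l+\delta c(y)$ for $l\in\ZZ$ and $|y|\leq M$, and let $C$ be the identity elsewhere. Choose $x_0$ with $\pi_1(x_0)=N_0\theta$, and apply $W_C$ to it $Q$ times, numbering the passes $N=N_0,\dots,N_0+Q-1$. Just before and just after the factor $C^{e_j}$ in pass $N$, define the {\it level} of the current point $x$ to be
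\[
\xi=(\pi_j(x)-N\theta)/\delta .
\]
The initial level is $0$. The maps $g_j$ do not change the level, since $\pi_{j+1}g_j=\pi_j$ and $\pi_{n+1}=\pi_1-\theta$.

If $x=l+\delta y$ with $|y|\leq M$, then $\xi=b+\lambda_jy+o(1)$ as $\delta\to0$, uniformly in $y$, where $b$ is the centre of $(N,j,l)$. In this case $C^{e_j}$ changes the level to $k_{j,b}(\xi)+o(1)$. If $x$ is not of this form, the level does not change. Since $\pi_j$ is monotone, $\xi$ is then within $o(1)$ of the complement of every interval $b+\lambda_j(-M,M)$ belonging to $(N,j)$. So the kicks of $(N,j)$ move $\xi$ by $o(1)$.

Put $B'=B+2+M\lambda_{\max}$. As long as the level stays in $[-B-1,B+1]$, neither it nor the model orbit moves at a step $(N,j)$ that has no centre in $[-B',B']$. By (2), only boundedly many steps remain. The kicks are uniformly equicontinuous, so induction over these steps shows that the level stays within $o(1)$ of the model orbit.

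For small $\delta$ the final level therefore exceeds $1$. By (1),
\[
\pi_1(W_C^Q(x_0))>(N_0+Q)\theta+\delta\geq\pi_1(x_0+P).
\]
Hence $W_C^Q(x_0)>x_0+P$, and $\tau(W_C)\geq P/Q>\theta$.
\end{proof}

\subsection{Unbounded partial quotients}
Here the kicks arrive in long, well separated runs. We choose $c$ so that each run acts as a moving train of bumps. A train of the right sign carries the orbit with it, while a train of the wrong sign passes by at little cost.

\begin{prop}\label{prop:unbounded}
If the partial quotients of $\theta$ are unbounded, then the hypotheses of Lemma \ref{lem:transfer} can be satisfied.
\end{prop}
\begin{proof}
Take a sequence of convergents $p/q$ of $\theta$ whose successors $p^+/q^+$ satisfy $q^+/q\to\infty$. Put $\delta=|q\theta-p|$, and pass to a subsequence on which the sign $\sigma$ of $q\theta-p$ is constant. Recall that $p^+-q^+\theta$ has sign $\sigma$ and absolute value less than $\delta$. So (1) holds with $(P,Q)$ equal to one of $(p^+,q^+)$ and $(p^++p,q^++q)$.

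\smallskip\noindent{\bf Step 1.} ({\it Runs and packets}.)
A {\it run} is a family of triples $(N+uq,j,l+up)$ with $u\in\ZZ$. Increasing $u$ by $1$ changes the centre by $-\sigma$. So each run has exactly one member with centre in $[0,1)$, and we call its time the {\it base time} of the run.

The first return times of the rotation by $\theta$ to a half-open arc of length $\delta$ are $q^+$ and $q^++q$. These are therefore the gaps between consecutive base times of phase $j$. After passing to a subsequence, the base times of phase $j$, divided by $q^+$, converge to a coset of $\ZZ$ in $\RR$. Choose $s$ outside these $n$ cosets, and put $N_0=\lfloor sq^+\rfloor$.

The interval $[N_0,N_0+Q)$ now contains exactly one base time $N_j$ of each phase $j$. The distance from any base time to either end of the interval, divided by $q$, tends to infinity. This gives (2). Let $b_j\in[0,1)$ be the centre at time $N_j$. Passing to a further subsequence, assume that $b_j$ converges to some $\bar b_j$, and that each ratio $(N_j-N_{j'})/q$ converges in $[-\infty,\infty]$.

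Discard the phases with $\lambda_j=0$. Put $j$ and $j'$ in the same {\it packet} if $\lambda_j=\lambda_{j'}$ and $(N_j-N_{j'})/q$ has a finite limit. The {\it weight} of a packet at $o\in\RR/\ZZ$ is the sum of the $e_j$ over those of its phases with $\bar b_j\equiv o$. Since $\sum e_j\lambda_j\neq0$, some weight is nonzero. Replacing $c$ by $c^{-1}$ has the same effect as reversing every $e_j$, so we may assume that some weight is positive.

\smallskip\noindent{\bf Step 2.} ({\it The choice of $c$}.)
Put $S=(4n+4)/\lambda_{\min}$ and $B=3nS\lambda_{\max}+1$. Let $\ell=S/K$, where the integer $K$ is so large that $\ell<1$,
\[
3n\lambda_{\max}\ell\leq\tfrac12,\qquad 9nS\lambda_{\max}^2\ell\leq1,
\]
and $3\lambda_{\max}\ell$ is less than the distance between any two distinct $\bar b_j$ in $\RR/\ZZ$. Let $c_0$ be a homeomorphism of $[0,3\ell]$ that moves some point to the right by $2\ell$.

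By Dirichlet's theorem there are arbitrarily large $\Delta$ such that, for every $\lambda\in\vL$, the number $\lambda\Delta$ is within $\lambda\ell/2$ of an integer. Choose a large such $\Delta$, and then a much larger $Y$; Step 3 says how large they must be. Let $c$ be a translated copy of $c_0$ on each of the intervals
\[
Z_i=\sigma(Y+i\Delta)+i\ell+[0,3\ell],\qquad 0\leq i<K,
\]
and let $c$ be the identity elsewhere.

\smallskip\noindent{\bf Step 3.} ({\it The order of the kicks}.)
The kick of phase $j$ at time $N_j+uq$ is a product of {\it pieces} supported on the intervals $b_j-u\sigma+\lambda_jZ_i$. If such a piece meets $[-B,B]$, then
\[
|u-\lambda_j(Y+i\Delta)|\leq B+1+\lambda_{\max}(S+3).
\]
The right-hand side does not depend on $\Delta$ or $Y$. For $\Delta$ large, the pieces of a given packet that meet $[-B,B]$ therefore occur in order of increasing $i$. For $Y$ large compared with $K\Delta$, and $\delta$ small, such pieces from different packets are not interleaved. Indeed, two packets either have different values of $\lambda$, or have base times whose difference divided by $q$ is unbounded.

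Fix a packet, with $\lambda_j=\lambda$, and fix $i$. As $u$ varies, the supports of the pieces run through all integer translates. In the limit $\delta\to0$, two pieces are either powers of one homeomorphism or have disjoint supports, so their order is irrelevant. Their combined effect is
\[
T_{v_i}\Phi T_{-v_i},\qquad v_i=\lambda\sigma(Y+i\Delta)+\lambda i\ell .
\]
Here $\Phi\in\vH$ is supported on the intervals $\bar b_j+[0,3\lambda\ell]+\ZZ$, with $j$ in the packet. On each of them it is a rescaled copy of $c_0$, raised to the corresponding weight. For each pair $(j,i)$ the orbit is moved by at most one piece, and by at most $3\lambda_j\ell$. So the model orbit stays in $[-B,B]$.

\smallskip\noindent{\bf Step 4.} ({\it The displacement}.)
Modulo $\ZZ$, the difference $v_{i+1}-v_i$ equals a number $\alpha\in[\lambda\ell/2,\,3\lambda\ell/2]$. The whole packet therefore acts as
\[
T_{v_0+K\alpha}\,(T_{-\alpha}\Phi)^K\,T_{-v_0},
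\]
and this map moves every point by more than $K\big(\alpha+\tau(T_{-\alpha}\Phi)\big)-1$.

If the packet has a positive weight, then $\Phi$ moves some point to the right by at least $2\lambda\ell>\alpha$. Hence $\tau(T_{-\alpha}\Phi)\geq0$, and the displacement exceeds $S\lambda/2-1\geq2n+1$.

For an arbitrary packet, let $\varpi:\RR\to\RR$ have derivative $0$ on the intervals supporting $\Phi$ and derivative $1$ elsewhere. Then $\varpi(x+1)=\varpi(x)+L$ with $L\geq1-3n\lambda\ell$. Moreover $\varpi\Phi=\varpi$, so $\varpi T_{-\alpha}\Phi\geq\varpi-\alpha$. It follows that $\tau(T_{-\alpha}\Phi)\geq-\alpha/L$. The displacement therefore exceeds
\[
-K\alpha(1/L-1)-1\geq-9nS\lambda^2\ell-1\geq-2 .
\]

There are at most $n$ packets, so the total displacement in the limit is at least $2n+1-2(n-1)=3$. This gives (3) for small $\delta$.
\end{proof}

\subsection{Bounded partial quotients}
Here the model converges to a linear flow on a torus. The perturbation has two parts. The first produces no net motion, but it changes the densities $\lambda_j$ in certain places. The second exploits that change to first order.

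\begin{prop}\label{prop:bounded}
If the partial quotients of $\theta$ are bounded, then the hypotheses of Lemma \ref{lem:transfer} can be satisfied.
\end{prop}
\begin{proof}
Consider the lattices
\[
\Lambda_\delta=\{((l-N\theta)/\delta,\ N\delta)\mid l,N\in\ZZ\}\subset\RR^2,
\]
which have covolume $1$. We call the first coordinate horizontal and the second vertical. By hypothesis there is $\gamma>0$ with $|N|\,|l-N\theta|\geq\gamma$ whenever $N\neq0$. By Mahler's compactness theorem, $\Lambda_\delta$ converges along some sequence $\delta\to0$ to a lattice $\Lambda$ of covolume $1$. Every nonzero $(x,t)\in\Lambda$ satisfies $|xt|\geq\gamma$. So the horizontal and vertical flows on $\TT=\RR^2/\Lambda$ have no closed orbits, and are uniquely ergodic.

The points $(b,N\delta)$ attached to the triples of phase $j$ form a coset of $\Lambda_\delta$. We may assume that these cosets converge to a coset $\zeta_j\in\TT$ of $\Lambda$. In the {\it limit model}, the kick $k_{j,b}$ is applied at time $t$ for each $(b,t)\in\zeta_j$, and simultaneous kicks are applied in an arbitrary order. We shall construct $c$ so that, however these orders are chosen, every orbit of the limit model is bounded on bounded time intervals and tends to $+\infty$, uniformly in the choices.

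This suffices. Start at $0$, at a time $t_1$ at which no kick occurs. Choose $(x,t)\in\Lambda$ with $0<x<1$ and $t$ so large that the orbit has passed $3$ at time $t_1+t$. No kick occurs at that time either, since the set of kick times is invariant under adding $t$. The vector $(x,t)$ is a limit of vectors $((P-Q\theta)/\delta,Q\delta)\in\Lambda_\delta$. With $N_0=\lfloor t_1/\delta\rfloor$, conditions (1) and (2) hold. Along a subsequence on which the finitely many relevant kicks occur in a fixed order, the model orbit converges to an orbit of the limit model. This gives (3).

From now on we ignore the phases with $\lambda_j=0$.

\smallskip\noindent{\bf Step 1.} ({\it A combination that cancels along vertical lines}.)
We write $[\,\cdot\,]$ for basis elements of integral group rings. Fix $(x_0,t_0)\in\Lambda$ with $t_0>0$, and define a finitely supported function $m:\RR\to\ZZ$ by
\[
\sum_ym(y)[y]=\prod_{\lambda'\in\vL}\big(1-[x_0/\lambda']\big)\in\ZZ[\RR].
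\]
For $\lambda\in\vL$ define elements of $\ZZ[\TT]$ by
\[
A_\lambda=\sum_{j\,:\,\lambda_j=\lambda}e_j[\zeta_j],\qquad
E_\lambda=A_\lambda\sum_ym(y)[(\lambda y,0)]=A_\lambda\prod_{\lambda'\in\vL}\big(1-[(\lambda x_0/\lambda',0)]\big).
\]
Nonzero horizontal vectors have infinite order in $\TT$, so the factors of the last product are not zero divisors. Thus $E_\lambda=0$ if and only if $A_\lambda=0$.

The factor with $\lambda'=\lambda$ equals $1-[(0,-t_0)]$. Expanding the other factors expresses $E_\lambda$ as an integer combination of boundaries of finitely many vertical segments of length $t_0$. Let $S_\lambda\subset\TT$ be the union of all the closed segments in this expansion. Their endpoints include all the points $\zeta_j+(\lambda y,0)$ with $\lambda_j=\lambda$ and $m(y)\neq0$.

The same combination of the indicator functions of the half-open segments is a function $U_\lambda:\TT\to\ZZ$ supported in $S_\lambda$. As one moves upward through a point, $U_\lambda$ jumps by the coefficient of $E_\lambda$ at that point. It vanishes identically if and only if $A_\lambda=0$.

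Let $\deg A_\lambda$ be the sum of the coefficients of $A_\lambda$. Since $\sum_\lambda\lambda\deg A_\lambda=\sum e_j\lambda_j\neq0$, we may define
\[
\lambda^*=\max\{\lambda\mid A_\lambda\neq0\},\qquad\lambda_*=\min\{\lambda\mid\deg A_\lambda\neq0\}.
\]
For $s>0$ let $J_\lambda=\int_{S_\lambda}(s^{-2U_\lambda}-1)\,dt$, where $dt$ is vertical length. Then $J_{\lambda^*}$ is a nonzero Laurent polynomial in $s$. Fix $s$ so that $J_{\lambda^*}\neq0$.

\smallskip\noindent{\bf Step 2.} ({\it Two generic points}.)
There is a countable set $X\subset\RR$ such that, for all $j,\lambda,y$ and $y_1$,
\[
\zeta_j+(\lambda_jy,0)\in S_\lambda+(\lambda y_1,0)\quad\Longrightarrow\quad y\in(\lambda/\lambda_j)y_1+X .
\]
Choose $y_1$ outside a countable set, so that the following two conditions hold. The sets $S'_\lambda=S_\lambda+(\lambda y_1,0)$ are pairwise disjoint. The sets $\varrho y_1+X$ are pairwise disjoint as $\varrho$ ranges over the ratios of elements of $\vL$.

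Let $U:\TT\to\ZZ$ equal the translate of $U_\lambda$ on each $S'_\lambda$, and vanish elsewhere. Put
\[
D(y)=\sum_je_j\lambda_j^2\,s^{-2U(\zeta_j+(\lambda_jy,0))}.
\]
We claim that $D(y)\neq0$ for infinitely many $y$. If $\sum e_j\lambda_j^2\neq0$, this holds for all but countably many $y$. Otherwise we may replace $s^{-2U}$ by $s^{-2U}-1$ in the formula for $D$. Take $\varrho=\lambda^*/\lambda_*$, and sum $D(y)$ over all $y\in(\varrho y_1+X)\cap[0,L]$. By the choice of $y_1$, phase $j$ contributes exactly at those $y$ where it crosses $S'_{\varrho\lambda_j}$. A horizontal segment of length $\lambda_jL$ crosses a vertical segment of length $t$ asymptotically $\lambda_jLt$ times. So the sum, divided by $L$, converges as $L\to\infty$ to
\[
\sum_{\lambda\in\vL}\lambda^3(\deg A_\lambda)\,J_{\varrho\lambda},
\]
where $J_{\varrho\lambda}=0$ if $\varrho\lambda\notin\vL$. For $\lambda<\lambda_*$ the degree vanishes. For $\lambda>\lambda_*$ we have $\varrho\lambda>\lambda^*$, so $J_{\varrho\lambda}=0$. The limit is therefore $\lambda_*^3(\deg A_{\lambda_*})J_{\lambda^*}\neq0$, which proves the claim.

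A horizontal line passes through each point of $\TT$ at most once. We can therefore choose $y_2\notin y_1+\supp m$ with $D(y_2)\neq0$, such that no point $\zeta_j+(\lambda_jy_2,0)$ is an endpoint of one of the segments making up the sets $S'_\lambda$.

\smallskip\noindent{\bf Step 3.} ({\it A perturbation with no net effect}.)
Let $f$ be a smooth diffeomorphism of $\RR$, supported in $[-\varepsilon,\varepsilon]$, with $f(0)=0$ and $f'(0)=s$. Put $f_\lambda(x)=\lambda f(x/\lambda)$. Take $\varepsilon<1/\lambda_{\max}$ so small that:
\begin{itemize}
\item the $\varepsilon$-neighbourhoods of the points of $y_1+\supp m$ are disjoint and avoid $y_2$;
\item the horizontal $\lambda\varepsilon$-neighbourhoods of the sets $S'_\lambda$ are disjoint unions of embedded rectangles, and are disjoint from one another;
\item each point $\zeta_j+(\lambda_jy_2,0)$ lies either in some $S'_\lambda$ or outside all the closed rectangles.
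\end{itemize}
Let $c_1$ act as $f^{m(y)}$ centred at $y_1+y$ for each $y\in\supp m$, and as the identity elsewhere.

For each time $t$, define a diffeomorphism $\Psi_t$ of the horizontal line $\RR\times\{t\}$ as follows. Near each point $\zeta$ of that line which projects into some $S'_\lambda$, let $\Psi_t$ be $f_\lambda^{-U(\zeta)}$ centred at $\zeta$. Elsewhere let it be the identity. If an orbit is at $\xi$ at time $t$, call $\Psi_t(\xi)$ its {\it corrected position}. This differs from $\xi$ by at most $2$.

The kicks defined by $c_1$ are made of powers of the maps $f_\lambda$, centred at endpoints of the segments. Simultaneous ones commute. The total exponent applied at a point equals the jump of $U$ there. Hence the kicks of $c_1$ do not change the corrected position.

\smallskip\noindent{\bf Step 4.} ({\it A first order drift}.)
The horizontal derivative $\Psi'$ of $\Psi_t$ is a function on $\TT$. It is smooth near each point $\zeta_j+(\lambda_jy_2,0)$, and equals $s^{-U}$ at that point. So the function
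\[
\wt D(y)=\sum_je_j\lambda_j^2\,\Psi'(\zeta_j+(\lambda_jy,0))^2
\]
is continuous near $y_2$, and $\wt D(y_2)=D(y_2)\neq0$. Choose a smooth function $\phi$, supported very near $y_2$, with $\kappa=\int\phi\wt D>0$. Let $c_2$ be the time-$\eta$ map of the vector field $\phi$, and put $c=c_1c_2$. If $\supp\phi$ is small enough, the kicks of $c_2$ have supports in $\TT$ disjoint from those of $c_1$.

A kick of $c_2$ of phase $j$ changes the corrected position $\hat\xi$ by $\eta v_j(\hat\xi)+O(\eta^2)$. Here $v_j$ is a smooth function supported on a short horizontal segment of $\TT$. At the image under $\Psi_t$ of $\zeta_j+(\lambda_jy,0)$, its value is $e_j\lambda_j\phi(y)\Psi'$. Since $d\hat\xi=\lambda_j\Psi'\,dy$, we have
\[
\sum_j\int v_j\,d\hat\xi=\int\phi\wt D=\kappa .
\]
By unique ergodicity of the vertical flow, there is $T>0$ such that the sum of the $v_j$ over the crossings of any vertical segment of length $T$ is at least $\kappa T/2$. The number of kicks near such a segment is bounded. So over any time interval of length $T$, the corrected position moves by $O(\eta)$ and increases by at least
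\[
\eta\kappa T/2-O(\eta^2).
\]
These estimates do not depend on the order of simultaneous kicks. For small $\eta>0$ the increase is positive, so every orbit tends to $+\infty$ at a definite rate, as required.
\end{proof}

Theorem \ref{thm:closing} follows from Lemma \ref{lem:transfer} and Propositions \ref{prop:unbounded} and \ref{prop:bounded}.

\section{Rationality and slippery points}\label{sec:main}

\subsection{Rationality}
We can now prove the theorem from which both conjectures follow.

\begin{thm}\label{thm:main}
Let $\br\in\RR^d$, let $I$ be a set of indices with $r_i$ rational, and let $w\in F$ be non-elementary in $\Gamma_I$. Then $R_I(w;\br)$ is a rational number $p/q$. Moreover, there are $\rho\in\vR_I(\br)$ and $x\in\RR$ with $\rho(w)^q(x)>x+p$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:compact}, the value $\theta=R_I(w;\br)$ is attained at some $\rho$. Suppose that $\theta$ is irrational. By Corollary \ref{cor:linear}, $\theta\neq h(w;\br)$, so Lemma \ref{lem:imbalance} provides an index $i$.

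For $C\in\vH$, let $\rho_C\in\vR_I(\br)$ be obtained from $\rho$ by replacing $\rho(a_i)$ with $C^{-1}\rho(a_i)C$. Then $\rho_C(w)$ has the form $W_C$ of Section \ref{sec:closing}, with some of the $g_j$ possibly trivial. Each letter $s_j=a_i^{\pm1}$ contributes a factor $C$ at which the measure is $\nu_j$, and a factor $C^{-1}$ at which the measure is $\nu_{j+1}$. The signed measure in Theorem \ref{thm:closing} is therefore the nonzero sum in Lemma \ref{lem:imbalance}. That theorem gives $C$ with $\tau(\rho_C(w))>\theta$, a contradiction.

So $\theta$ is rational, and the last assertion is Lemma \ref{lem:blowup}.
\end{proof}

Taking $I=\emptyset$ proves Theorem \ref{thm:intro-rat} and Conjecture \ref{conj:rat}.

\begin{cor}\label{cor:rational}
The number $R(w;\br)$ is rational unless $w$ is conjugate to $a_i^m$ with $mr_i$ irrational.
\end{cor}

The same holds for the smallest translation number of $w$, which is $-R(w^{-1};\br)$. We can also drop the constraints on the generators.

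\begin{cor}
For $w\in[F,F]$, the maximum of $\tau(\rho(w))$ over all homomorphisms $\rho:F\to\vH$ exists and is rational.
\end{cor}
\begin{proof}
Composing the generators with integer translations does not change $\rho(w)$. So we may assume that $\tau(\rho(a_i))\in[0,1]$, and the maximum exists by Lemma \ref{lem:compact}. It equals $R(w;\br)$ for some $\br$, and Corollary \ref{cor:rational} applies.
\end{proof}

\subsection{Slippery points}
In this subsection $I$ is the set of {\it all} indices for which $r_i$ is rational, so that $\Gamma_I=\Gamma(\br)$. We write $\br'<\br$ if $r_i'<r_i$ for every $i$. The following comparison is essentially the description of $R(w;\br-)$ given in \cite{CW}.

\begin{lem}\label{lem:dominate}
Let $w$ be positive, let $\br'<\br$, and let $\rho'\in\vR_\emptyset(\br')$. Then there is $\rho\in\vR_I(\br)$, with each $\rho(a_i)$ conjugate to $T_{r_i}$, such that $\rho'(w)<\rho(w)$ pointwise.
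\end{lem}
\begin{proof}
Let $g=\rho'(a_i)$ and $k=\frac1N(\id+g+\dots+g^{N-1})\in\vH$. For large $N$ we have $kg-k=(g^N-\id)/N<r_i$, and so $g<k^{-1}T_{r_i}k$. Take the right-hand side as $\rho(a_i)$. Since $w$ is positive, the inequalities pass from the generators to $w$.
\end{proof}

\begin{thm}\label{thm:slippery}
Let $w$ be a positive word and let $\br\in\RR^d$.
\begin{enumerate}
\item If $w$ is elementary in $\Gamma(\br)$, then $\br$ is slippery and $R(w;\br-)=h(w;\br)$.
\item If $w$ is non-elementary in $\Gamma(\br)$, then $\br$ is not slippery and $R(w;\br-)$ is rational.
\end{enumerate}
\end{thm}
\begin{proof}
For (1), let $\br'<\br$, and choose $\rho'$ attaining $R(w;\br')$. Let $\rho$ be given by Lemma \ref{lem:dominate}. As $w$ is elementary, $\rho(w)$ is conjugate to the translation by $h(w;\br)$. After that conjugation, the strict inequality $\rho'(w)<\rho(w)$ and compactness of the circle give $R(w;\br')<h(w;\br)$. On the other hand $R(w;\br')\geq h(w;\br')$, which tends to $h(w;\br)$ as $\br'\to\br$. So the supremum is $h(w;\br)$, and it is not attained.

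For (2), Theorem \ref{thm:main} gives $R_I(w;\br)=p/q$, together with $\rho\in\vR_I(\br)$ and $x$ such that $\rho(w)^q(x)>x+p$. By Lemma \ref{lem:dominate}, $R(w;\br-)\leq p/q$.

Put $\rho'(a_i)=T_{-\varepsilon}\rho(a_i)$ and $r_i'=\tau(\rho'(a_i))$, where $\varepsilon>0$. If $r_i$ is irrational, then $r_i'<r_i$ by the facts recalled in Section \ref{sec:prelim}. If $r_i$ is rational, then $\rho'(a_i)^{q_i}<T_{p_i}$ pointwise, so again $r_i'<r_i$. For small $\varepsilon$ we still have $\rho'(w)^q(x)>x+p$. Hence $R(w;\br')\geq p/q$, and the supremum is attained.
\end{proof}

This proves Theorem \ref{thm:intro-slip}, and with it Conjecture \ref{conj:slip}.

\begin{eg}
For $w=ab$, the point $(r_1,r_2)$ is slippery exactly when $r_1$ or $r_2$ is an integer. For $w=abaab$, the point $(1/2,1/2)$ is slippery because $abaab=a$ in $\ZZ/2\ZZ*\ZZ/2\ZZ$, and $R(w;\br-)=5/2$ there. A positive word involving at least two generators has no slippery point all of whose coordinates are irrational.
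\end{eg}

Our argument passes to limits, and gives no bound on the denominator of $R(w;\br)$. Calegari and Walker also propose a refined, quantitative form of the Slippery Conjecture. It asserts that if $w$ is a product of $m$ blocks $a^ib^j$ with $i,j>0$, and $R(w;\br)$ has denominator $q$, then $R(w;\br)-h(w;\br)\leq m/q$. We have not proved this. Theorem \ref{thm:intro-rat} allows the corresponding question to be asked for all words.

\begin{quest}
Given $w\in F$, is there a constant $C(w)$ such that $R(w;\br)-h(w;\br)\leq C(w)/q$ whenever $R(w;\br)$ has denominator $q$?
\end{quest}

\end{document}
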